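\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\FF_{\!p}}
\newcommand{\Fq}{\FF_{\!q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Irreducibility of dynatomic curves in positive characteristic]{Expansions at infinity and irreducibility of dynatomic curves in positive characteristic}
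\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all periodic and preperiodic dynatomic curves of the family $x^2+c$ are geometrically irreducible in characteristic $p$, for every odd prime $p$ outside an explicit sparse set. This set does not depend on the period or the preperiod, and it has thirteen elements below $10^9$.\\
The proof determines the possible leading terms at infinity of a rational function whose zeros and poles are preperiodic.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

In arithmetic dynamics, the role of the modular curves is played by the dynatomic curves, which parametrize quadratic polynomials with a marked periodic or preperiodic point. In characteristic zero these curves are irreducible, and they are expected to stay irreducible modulo every odd prime. We first study the expansions at infinity of the factors of their defining polynomials, and then deduce the expected irreducibility for all primes outside a sparse set. The statements require some notation.

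Let $f(x)=x^2+c$, and write $x_i=f^i(x)\in\ZZ[c,x]$ for the iterates, with $x_0=x$. For $m,n\geq 1$, the \textit{dynatomic polynomials} are
\[ \Phi_{0,n}=\Phi_n(c,x):=\prod_{d\mid n}(x_d-x)^{\mu(n/d)},\qquad
\Phi_{m,n}:=\frac{\Phi_n(c,x_m)}{\Phi_n(c,x_{m-1})}. \]
They lie in $\ZZ[c,x]$ and are monic in $x$. A general point of the curve $\Phi_{m,n}=0$ is a pair $(c,x)$ such that $x$ has \textit{portrait} $(m,n)$, i.e.~enters a cycle of exact length $n$ after exactly $m$ steps.

The irreducibility of these curves over $\mathbb{C}$ goes back to Bousch \cite{Bou}; see also Lau--Schleicher \cite{LS}, Morton \cite{Mor} and Gao \cite{Gao}. In odd characteristic $p$, Morton showed that $\Phi_n$ is absolutely irreducible if $p$ does not divide a certain discriminant $D_n$. Doyle, Krieger, Obus, Pries, Rubinstein-Salzedo and West proved the same when $p\nmid n$ and $p$ divides a specific factor $D_{n,n}$ of $D_n$ at most once (see \cite[Thms.~B--D]{DKOPRW}). These criteria have to be checked separately for each $n$. Good reduction alone cannot give a result for all $n$, as the curve $\Phi_n=0$ is singular modulo $p$ whenever $p\mid n$ and $n>3$ (see \cite[\S 2.1]{DKOPRW}).

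Doyle and Poonen \cite{DP} showed that the degrees and the gonalities of the irreducible components in characteristic $p$ tend to infinity. They report computer experiments suggesting that all $\Phi_{m,n}$ are irreducible in odd characteristic, and record this as unproved (see \cite[\S 2]{DP}). To our knowledge, it was not known for a single prime $p$.

We call a prime $p$ \textit{exceptional} if
\[ p=\frac{2^{\ell^k}-1}{2^{\ell^{k-1}}-1}\qquad\text{for some prime $\ell$ and some $k\geq 1$.} \]
There are $O(\log y/\log\log y)$ exceptional primes up to $y$. Those below $10^9$ are
\[ 3,\ 5,\ 7,\ 17,\ 31,\ 73,\ 127,\ 257,\ 8191,\ 65537,\ 131071,\ 262657,\ 524287. \]
Our main result settles the question for all other odd primes (see Thm.~\ref{thm:irreducible}).

\begin{thmA}
Let $p$ be an odd prime which is not exceptional, and let $K$ be a field of characteristic $p$. Then $\Phi_{m,n}$ is irreducible in $K[c,x]$ for all $m\geq 0$ and $n\geq 1$.
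\end{thmA}

For the exceptional primes our proof does not apply, and the question remains open. Remark \ref{rem:exceptional} shows which step fails.

Theorem A is derived from a product expansion in terms of the functions
\[ T_{i,j}:=\frac{x_j+x_i}{x_j-x_i},\qquad 0\leq i<j. \]

\begin{thmB} (Theorem \ref{thm:product})\\
Let $p$ be as in Theorem A. Let $P,Q\in\Fp[c,x]$ be monic of the same degree in $x$, and assume that all their roots over $\Fp(c)$ are preperiodic for $f$. Then for every $N\geq 1$ there are integers $n_{i,j}$, almost all zero, such that
\[ \frac{P}{Q}\equiv\prod_{i<j}T_{i,j}^{\,n_{i,j}}\pmod{x^{-N}}\qquad\text{in }\Fp[c]\ps{x^{-1}}. \]
\end{thmB}

As in \cite[Lemma 1]{Mor} and \cite[\S 4]{DP}, we work at the place $c=\infty$, where the preperiodic points lie in a Cantor set and are labeled by sequences of signs. Doyle and Poonen compare the size of the roots at this place with the fact that the coefficients of a factor are polynomials in $c$. We make the same comparison, but only for the first term in the expansion of $P/Q-1$, and we use all levels of the Cantor set. An induction over these levels shows that this term is the first term of a power of some $T_{i,j}$, which gives Theorem B. Roughly speaking, the divisor of any factor of $\Phi_{m,n}$ is therefore a limit of combinations of the divisors of the $x_j-x_i$. A Fourier argument on the group of sign sequences turns this into Theorem A. No result from characteristic zero is used.

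Section \ref{sec:generalities} fixes the notation and collects the basic properties of the Cantor set and of the exceptional primes. The leading terms are determined in Section \ref{sec:leading}. Theorem B is proved in Section \ref{sec:product}, and Theorem A in Section \ref{sec:irreducible}. We close in Section \ref{sec:final} with an application to gonality and with a comment on the exceptional primes.

\section{Generalities}\label{sec:generalities}

\subsection{Basic notation}
The following symbols keep their meaning throughout.

\begin{tabbing}
\hspace*{3.6cm} \= \kill
$p$ \> an odd prime,\\
$\pi$ \> a uniformizer above $c=\infty$, with $c=-\pi^{-2}$,\\
$\cO=\Fp\ps{\pi}$ \> the valuation ring of $\Fp\ls{\pi}$,\\
$z=\pi x$ \> the rescaled coordinate,\\
$t=z^2-1$ \> a local parameter at both $z=1$ and $z=-1$,\\
$\varphi(z)=(z^2-1)/\pi$ \> the map $f$ in the coordinate $z$,\\
$R=\Fp[z,t^{-1}]$ \> the rational functions with poles only at $\pm1$ and $\infty$,\\
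$\mfrak=(\pi,z^{-1})$ \> the maximal ideal of $\Fp\ps{\pi,z^{-1}}$,\\
$\one_Z$ \> the characteristic function of a set $Z$.
\end{tabbing}

We also put $y_i:=\pi^{2^i}x_i=\pi^{2^i-1}\varphi^i(z)$. Then $y_0=z$ and $y_{i+1}=y_i^2-\pi^{2^{i+1}-2}$. Hence $y_i\in\cO[z]$ is monic of degree $2^i$, and
\begin{equation}\label{eq:y}
y_i\equiv t^{2^{i-1}}\pmod{\pi}\qquad\text{for } i\geq 1.
\end{equation}

\subsection{The Julia set at infinity}\label{subsec:julia}

We recall the standard coding of the preperiodic points (cf.~\cite[Lemma 1]{Mor}, \cite[\S 4.2]{DP}). For $\eps=\pm1$, the map $\psi_\eps(a)=\eps\sqrt{1+\pi a}$, defined by the binomial series, is a branch of $\varphi^{-1}$. It sends $\cO$ into $\eps+\pi\cO$ and contracts distances by the factor $|\pi|$. For every sequence of signs $(\eps_i)_{i\geq0}$, the nested compact sets $\psi_{\eps_0}\circ\cdots\circ\psi_{\eps_l}(\cO)$ therefore have exactly one common point $a$. Let $J\subset\cO$ be the set of these points. The signs are recovered as
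\[ \eps_i(a)=\bigl(\varphi^i(a)\bmod\pi\bigr)\in\{\pm1\}. \]
So $J$ is in bijection with the set of all sign sequences, and $\varphi$ acts as the shift. Each point of $J$ has two preimages under $\varphi$, both in $J$, and $J=-J$.

For $i<j$, there are exactly $2^j$ sequences with $\eps_{j+l}=\eps_{i+l}$ for all $l\geq0$. As $x_j-x_i$ has degree $2^j$, its roots in the coordinate $z$ are simple and lie in $J$. By M\"obius inversion, the roots of $\Phi_{m,n}$ are simple too, and they are the points of $J$ of portrait $(m,n)$.

\subsection{Functions with divisor on the Julia set}

Let $\cG$ be the multiplicative group of the rational functions
\[ g=\prod_{a\in J}(z-a)^{\nu_g(a)}, \]
where $\nu_g:J\to\ZZ$ has finite support and $\sum_a\nu_g(a)=0$. Each $z-a$ is a unit of $R\ps{\pi}$, so $\cG\subset R\ps{\pi}^\times$. Expansion at $z=\infty$ is injective on $R$, and it gives
\[ g=\prod_{a}(1-a/z)^{\nu_g(a)}\in 1+z^{-1}\Fp\ps{\pi,z^{-1}}. \]
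Congruences modulo powers of $\pi$ may be read in either ring.

\begin{defn}
Order the pairs $(u,v)$ of nonnegative integers lexicographically, comparing $u$ first. For $g\in\cG\setminus\{1\}$, the \textit{leading exponent} $\lambda(g)$ is the least pair $(u,v)$ such that $\pi^uz^{-v}$ occurs in $g-1$. We let $\lambda(1)=\infty$.

If $M\geq1$ and $g\equiv1\pmod{\pi^M}$, we define $\rho_M(g)\in R$ by
\[ g\equiv 1+\pi^M\rho_M(g)\pmod{\pi^{M+1}}. \]
\end{defn}

The map $\rho_M$ turns products into sums. If $\lambda(g)=(M,S)$ with $M\geq 1$, then $\rho_M(g)$ has a zero of exact order $S$ at infinity. As all coefficients lie in $\Fp$, leading terms can be cancelled:
\begin{equation}\label{eq:cancel}
\text{if }\lambda(g)=\lambda(g')\neq\infty,\text{ then }\lambda(g\,g'^{\,\alpha})>\lambda(g)\text{ for some }\alpha\in\ZZ.
\end{equation}

We need two families of elements of $\cG$. One consists of the $T_{i,j}$. For the other, fix $b\in J$ with $b\equiv1\pmod\pi$, and let
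\[ E_j:=\frac{\varphi^j(z)+b}{\varphi^j(z)-b},\qquad j\geq0. \]
By Section \ref{subsec:julia} and the identity $(x_j-x_i)(x_j+x_i)=x_{j+1}-x_{i+1}$, all these functions belong to $\cG$.

\begin{lem}[{\bf Expansions of \boldmath$E_j$ and $T_{i,j}$}]\label{lem:ET}
Let $r\geq0$.
\begin{enumerate}
\item For $j\geq 0$, the series $E_j^{p^r}-1$ is a unit of $\Fp\ps{\pi,z^{-1}}$ times $\pi^uz^{-v}$, where $(u,v)=(p^r(2^j-1),\,p^r2^j)$.
\item For $0\leq i<j$, we have $\lambda(T_{i,j}^{p^r})=(M,M)$ with $M=p^r(2^j-2^i)$.
\item Let $j\geq1$, $M=p^r(2^j-1)$ and $N=p^r2^{j-1}$. Then
\[ \rho_M(E_j^{p^r})=2\,t^{-N}\qquad\text{and}\qquad\rho_M(T_{0,j}^{p^r})=2\,z^{p^r}t^{-N}. \]
\end{enumerate}
\end{lem}

\begin{proof}
We have
\[ E_j-1=\frac{2b\,\pi^{2^j-1}}{y_j-\pi^{2^j-1}b},\qquad
T_{i,j}-1=\frac{2\pi^{2^j-2^i}\,y_i}{y_j-\pi^{2^j-2^i}y_i}. \]
The denominators are monic of degree $2^j$ in $\cO[z]$. Together with \eqref{eq:y}, this gives the case $r=0$. The general case follows by raising to the power $p^r$.
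\end{proof}

\subsection{Exceptional primes}

The hypothesis on $p$ will be used only through the next lemma. Its proof relies on the following theorem of Bugeaud, Mignotte and Roy \cite{BMR}. If integers $X,Y>1$, $n>2$ and a prime $q$ satisfy $(X^n-1)/(X-1)=Y^q$, and if $(X,Y,n,q)\neq(18,7,3,3)$, then $X$ has a prime divisor congruent to $1$ modulo $q$. In particular, $X$ is not a power of $2$.

\begin{lem}\label{lem:distinct}
If $p$ is not exceptional, then the integers $p^r(2^j-1)$ with $r\geq0$ and $j\geq1$ are pairwise distinct.
\end{lem}

\begin{proof}
Otherwise $2^j-1=p^r(2^i-1)$ for some $j>i\geq1$ and $r\geq1$. Then $i\mid j$. Choose a prime $\ell$ dividing $j/i$, and let $\ell^k$ be the exact power of $\ell$ in $j$. Since $\ell^k\nmid i$, the value at $2$ of the $\ell^k$-th cyclotomic polynomial divides $(2^j-1)/(2^i-1)$. Hence
\[ \frac{X^\ell-1}{X-1}=p^s,\qquad\text{with } X=2^{\ell^{k-1}}\text{ and some } s\geq1. \]
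We show that $s=1$, which means that $p$ is exceptional. For odd $\ell$, this follows from the theorem just quoted. For $\ell=2$, we have $p^s-1=X$. If $s$ is odd, the odd integer $(p^s-1)/(p-1)$ divides $X$, so $s=1$. If $s$ is even, then $p^{s/2}\pm1$ are both powers of $2$, so $X=8$, which is not of the form $2^{2^{k-1}}$.
\end{proof}

\section{Description of the leading exponents}\label{sec:leading}

In this section, we determine the leading exponents $(u,v)$ with $v\geq u$. We argue by induction on $u$, passing from $J$ to its two halves.

Let $g\in\cG$. Modulo $\pi$, we have
\begin{equation}\label{eq:modpi}
g\equiv\Bigl(\frac{z+1}{z-1}\Bigr)^{d}\equiv E_0^{\,d},\qquad\text{where } d=\sum_{\eps_0(a)=-1}\nu_g(a).
\end{equation}
If $g\equiv1\pmod\pi$, then $d=0$, and so for each $\eps=\pm1$ the function
\[ g_\eps:=\prod_{\eps_0(a)=\eps}\bigl(z-\varphi(a)\bigr)^{\nu_g(a)} \]
is again in $\cG$. Its terms of lowest total degree are given by a polar part.

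\begin{lem}[{\bf Passing to a half of \boldmath$J$}]\label{lem:descent}
Let $M\geq1$, and let $g\in\cG$ satisfy $g\equiv1\pmod{\pi^M}$. Let $\sum_{v\geq1}h_vt^{-v}$ be the polar part of $\rho_M(g)$ at $z=\eps$. Then $h_v=0$ for $v>M$, and
\[ g_\eps\equiv 1+\sum_{v=1}^{M}h_v\,\pi^{M-v}z^{-v}\pmod{\mfrak^{M+1}}. \]
\end{lem}

\begin{proof}
Embed $R$ in $\Fp\ls{t}$ by $z=\eps\sqrt{1+t}$. If $\eps_0(a)=-\eps$, then $z-a$ is a unit of $\Fp\ps{t,\pi}$. If $\eps_0(a)=\eps$, then $z+a$ is such a unit, and
\[ (z-a)(z+a)=t-\pi\varphi(a). \]
The exponents $\nu_g(a)$ with $\eps_0(a)=\eps$ sum to zero. Hence $g=UV$ in $\Fp\ls{t}\ps{\pi}$, with $U\in\Fp\ps{t,\pi}$ and
\[ V=\prod_{\eps_0(a)=\eps}\bigl(1-\pi\varphi(a)/t\bigr)^{\nu_g(a)}=g_\eps(t/\pi). \]
Write $U=\sum_{l\geq0}U_l\pi^l$ and $V=1+\sum_{l\geq1}V_l\pi^l$, so that $U_l\in\Fp\ps{t}$ and $V_l\in t^{-1}\Fp[t^{-1}]$. Comparing coefficients of $\pi^0$ gives $U_0=1$. Inductively, for $1\leq l<M$ we get $U_l+V_l=0$, and thus $U_l=V_l=0$. Finally, $U_M+V_M=\rho_M(g)$, so $V_M=\sum_vh_vt^{-v}$. The claim follows, since substituting $t/\pi$ for the variable of $g_\eps$ sends $\pi^uz^{-v}$ to $\pi^{u+v}t^{-v}$.
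\end{proof}

\begin{defn}
A pair is \textit{basic} if it equals $(p^r(2^j-1),\,p^r2^j)=\lambda(E_j^{p^r})$ for some $j,r\geq0$.
\end{defn}

The leading exponent of $g_\eps$ need not belong to a term of lowest total degree. The next lemma removes the terms which are in the way.

\begin{lem}[{\bf Pole orders give leading exponents}]\label{lem:strip}
Let $M\geq1$, and assume that every leading exponent $(u,v)$ of an element of $\cG$ with $u<M$ and $v>u$ is basic. Let $g\in\cG$ satisfy $g\equiv1\pmod{\pi^M}$, and let $\rho_M(g)$ have a pole of exact order $N\geq M/2$ at $z=\eps$. Then $(M-N,N)$ is the leading exponent of an element of $\cG$.
\end{lem}

\begin{proof}
Let $\cS$ be the set of all $g'\in\cG$ with $g'\equiv g_\eps\pmod{\mfrak^{M+1}}$. By Lemma \ref{lem:descent}, for $g'\in\cS$ the pair $(M-N,N)$ is the least exponent of total degree at most $M$ occurring in $g'-1$. In particular $g'\neq1$.

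Suppose that no element of $\cS$ has leading exponent $(M-N,N)$. Then every $(u,v)=\lambda(g')$ with $g'\in\cS$ satisfies $u\leq M-N$ and $u+v>M$. It follows that $u<M$ and
\[ v>M-u\geq N\geq M-N\geq u, \]
so $(u,v)$ is basic.

We first find an element of $\cS$ which is congruent to $1$ modulo $\pi$. By \eqref{eq:modpi}, we have $g_\eps\equiv E_0^d\pmod\pi$ for some $d\in\ZZ$. If $d=0$, we take $g_\eps$. Otherwise, let $p^r$ be the exact power of $p$ in $d$. Then $\lambda(g_\eps)=\lambda(E_0^d)=(0,p^r)$, and so $p^r>M$. By Lemma \ref{lem:ET}(1), $E_0^d\equiv1\pmod{\mfrak^{M+1}}$, and we take $g_\eps E_0^{-d}$.

There are only finitely many basic pairs with $1\leq u<M$. Hence, among the $g'\in\cS$ with $g'\equiv1\pmod\pi$, there is one whose leading exponent $(u,v)$ is maximal. Write $(u,v)=\lambda(E)$ with $E=E_j^{p^r}$ for suitable $j$ and $r$. As $u+v>M$, Lemma \ref{lem:ET}(1) gives $E\equiv1\pmod{\mfrak^{M+1}}$. So all $g'E^\alpha$ lie in $\cS$ and are congruent to $1$ modulo $\pi$. By \eqref{eq:cancel}, this contradicts the maximality.
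\end{proof}

\begin{prop}[{\bf Classification of leading exponents}]\label{prop:leading}
Assume that $p$ is not exceptional. Let $g\in\cG\setminus\{1\}$ and $\lambda(g)=(M,S)$.
\begin{enumerate}
\item If $S>M$, then $(M,S)$ is basic.
\item If $S=M$, then $M=p^r(2^j-2^i)$ for some $r\geq0$ and $j>i\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove both parts by induction on $M$. If $M=0$, then \eqref{eq:modpi} shows that $S$ is a power of $p$, so $(M,S)$ is basic.

Let $M\geq1$ and $S\geq M$. The assumption of Lemma \ref{lem:strip} holds by induction. If $N>M/2$, then the pair $(M-N,N)$ in that lemma is itself basic, again by induction. We obtain:
\begin{itemize}
\item[$(*)$] If $\tilde g\in\cG$ is congruent to $1$ modulo $\pi^M$, and $\rho_M(\tilde g)$ has a pole of exact order $N>M/2$ at $1$ or at $-1$, then $M=p^r(2^j-1)$ and $N=p^r2^{j-1}$ for some $r\geq0$ and $j\geq1$.
\end{itemize}
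Put $h=\rho_M(g)$, and let $N_+,N_-\geq0$ be its pole orders at $1$ and $-1$. The function $h$ has no other poles, and it has a zero of order $S$ at infinity. Hence
\begin{equation}\label{eq:count}
M\leq S\leq N_++N_-.
\end{equation}

\textit{Suppose that $M$ is even.} As $p^r(2^j-1)$ is odd for $j\geq 1$, $(*)$ gives $N_\pm\leq M/2$. Then \eqref{eq:count} forces $S=M$ and $N_\pm=M/2$. By Lemma \ref{lem:strip}, $(M/2,M/2)$ is a leading exponent. By induction $M/2=p^r(2^j-2^i)$, and so $M=p^r(2^{j+1}-2^{i+1})$.

\textit{Suppose that $M$ is odd.} By \eqref{eq:count}, one of $N_\pm$ exceeds $M/2$. So $M=p^r(2^j-1)$ by $(*)$, and $r$ and $j$ are uniquely determined by Lemma \ref{lem:distinct}. Thus $N:=p^r2^{j-1}$ is the only pole order greater than $M/2$ which can occur in $(*)$. In particular $N_\pm\leq N$.

Since $z^{p^r}$ takes different values at $1$ and $-1$, there are integers $\alpha,\beta$ such that
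\[ \tilde h:=h-2(\alpha+\beta z^{p^r})\,t^{-N} \]
has pole order less than $N$ at both points. By Lemma \ref{lem:ET}(3),
\[ \tilde h=\rho_M\bigl(g\,E_j^{-\alpha p^r}\,T_{0,j}^{-\beta p^r}\bigr). \]
So $(*)$ shows that both pole orders of $\tilde h$ are at most $(M-1)/2$. On the other hand, $\tilde h$ vanishes at infinity to order at least $\min(S,\,2N-p^r)=M$. Therefore $\tilde h=0$, that is,
\[ h=2(\alpha+\beta z^{p^r})\,t^{-N}. \]
If $p\nmid\beta$, then $S=2N-p^r=M=p^r(2^j-2^0)$. If $p\mid\beta$, then $S=2N=p^r2^j$, and $(M,S)$ is basic.
\end{proof}

\section{The product expansion}\label{sec:product}

So far everything was local at $c=\infty$. We now use that the coefficients of a factor of $\Phi_{m,n}$ are polynomials in $c$. Let $\cG_0$ be the subgroup of those $g\in\cG$ whose expansion at infinity lies in $1+x^{-1}\Fp[c]\ps{x^{-1}}$. It contains all $T_{i,j}$, and by Section \ref{subsec:julia} it contains every quotient $P/Q$ as in Theorem B.

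\begin{thm}\label{thm:product}
Assume that $p$ is not exceptional. For every $g\in\cG_0$ and every $N\geq1$, there is a finite product $T$ of integral powers of the $T_{i,j}$ such that
\[ g/T\equiv1\pmod{\pi^Nz^{-N}}\qquad\text{in }\Fp\ps{\pi,z^{-1}}. \]
In particular, $g\equiv T\pmod{x^{-N}}$ in $\Fp[c]\ps{x^{-1}}$.
\end{thm}

\begin{proof}
Let $g\in\cG_0\setminus\{1\}$ and $\lambda(g)=(M,S)$. We have
\[ c^{\,l}x^{-v}=(-1)^l\,\pi^{v-2l}z^{-v}. \]
So for every monomial $\pi^uz^{-v}$ occurring in $g-1$, the difference $v-u$ is even and nonnegative. For a basic pair this difference is $p^r$, which is odd. By Proposition \ref{prop:leading}, we conclude that $S=M=p^r(2^j-2^i)$ for some $r\geq 0$ and $j>i\geq 0$.

By Lemma \ref{lem:ET}(2) and \eqref{eq:cancel}, we can multiply $g$ by a power of $T_{i,j}$ so that the leading exponent increases. The result is in $\cG_0$, so it is either $1$ or has leading exponent $(M',M')$ with $M'>M$. After at most $N$ steps, we reach an element $g/T\in\cG_0$ which is congruent to $1$ modulo $\pi^N$. All monomials $\pi^uz^{-v}$ of $g/T-1$ then satisfy $v\geq u\geq N$.
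\end{proof}

\section{Irreducibility of the dynatomic polynomials}\label{sec:irreducible}

We regard $J$ as a group under termwise multiplication of sign sequences. Each polynomial $A=\sum_{i\in I}X^i\in\FF_2[X]$ defines a character
\[ \chi_A:J\to\{\pm1\},\qquad\chi_A(a)=\prod_{i\in I}\eps_i(a). \]
For a finitely supported function $\nu:J\to\ZZ$, we put $\widehat\nu(A):=\sum_a\nu(a)\chi_A(a)\in\ZZ$.

A \textit{binomial} is a polynomial $D=X^i+X^j\in\FF_2[X]$ with $0\leq i<j$. Let $Z(D)\subset J$ be the set of roots of $x_j-x_i$. It is the subgroup on which all $\chi_A$ with $D\mid A$ are trivial, and $\eps_0,\ldots,\eps_{j-1}$ are free coordinates on it. So its character group is $\FF_2[X]/(D)$, and
\begin{equation}\label{eq:orth}
\widehat{\one_{Z(D)}}(A)=\begin{cases}2^{\deg D}&\text{if } D\mid A,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Moreover, $T_{i,j}=(x_{j+1}-x_{i+1})/(x_j-x_i)^2$, which gives
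\begin{equation}\label{eq:divT}
\nu_{T_{i,j}}=\one_{Z(XD)}-2\cdot\one_{Z(D)}.
\end{equation}

\begin{lem}[{\bf Congruences and Fourier coefficients}]\label{lem:fourier}
Let $l\geq 1$ and $g\in\cG$ with $g\equiv1\pmod{\pi^{2^l}}$. Then $\widehat{\nu_g}(A)\equiv0\pmod p$ for all $A$ of degree less than $l$.
\end{lem}

\begin{proof}
The series
\[ \frac{z}{g}\,\frac{dg}{dz}=\sum_{k\geq0}\Bigl(\sum_a\nu_g(a)\,a^k\Bigr)z^{-k} \]
is divisible by $\pi^{2^l}$. Hence $\sum_a\nu_g(a)F(a)\in\pi^{2^l}\cO$ for every $F\in\cO[z]$. For $A=\sum_{i\in I}X^i$, take
\[ F=\prod_{i\in I}y_i=\pi^e\prod_{i\in I}\varphi^i(z),\qquad e=\sum_{i\in I}(2^i-1)<2^l. \]
We obtain $\sum_a\nu_g(a)\prod_{i\in I}\varphi^i(a)\in\pi\cO$. The residue of this sum in $\Fp$ is $\widehat{\nu_g}(A)$.
\end{proof}

The products in Theorem \ref{thm:product} may involve arbitrarily large periods and preperiods. The next lemma allows us to discard those which are unrelated to $\Phi_{m,n}$.

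\begin{lem}\label{lem:rep}
Let $B\in\FF_2[X]$ be nonzero. Every residue class modulo $B$ contains a nonzero polynomial $A$ such that each binomial dividing $A$ also divides $B$.
\end{lem}

\begin{proof}
Let $A_0\neq0$ be in the class, and let $G=\gcd(A_0,B)$. Then $A_0/G$ is prime to $B/G$. By the prime number theorem for arithmetic progressions in $\FF_2[X]$ (see \cite[Thms.~2.2 and 4.8]{Ros}), the number of irreducible $P$ of degree $d$ with $P\equiv A_0/G\pmod{B/G}$ tends to infinity with $d$. For each of them, $GP\equiv A_0\pmod B$.

Let $d\geq2$, and suppose that a binomial $X^i+X^j$ divides $GP$ but not $G$. Then it equals $G'P$ for a divisor $G'$ of $G$. Here $i$ is the order of vanishing of $G'$ at $0$, and $j=d+\deg G'$. So $P$ is determined by $d$ and $G'$, and the number of such $P$ of degree $d$ is bounded independently of $d$. For large $d$ we can choose $P$ different from all of them, and take $A=GP$.
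\end{proof}

\begin{thm}\label{thm:irreducible}
Assume that $p$ is not exceptional, and let $K$ be a field of characteristic $p$. Then $\Phi_{m,n}$ is irreducible in $K[c,x]$ for all $m\geq0$ and $n\geq1$.
\end{thm}

\begin{proof}
Let $Q\in K[c,x]$ be a nonconstant factor of $\Phi_{m,n}$. We may take it to be monic in $x$, of degree $d\geq1$. Its roots in $K\ls{\pi}$ are of the form $x=a/\pi$, where $a$ runs through a set $W\subset J$ of $d$ points of portrait $(m,n)$. Hence the coefficients of $Q$ lie in $K[c]\cap\Fp\ls{\pi}=\Fp[c]$.

Put $B=X^m+X^{m+n}$, so that $W\subset Z(B)$. Then
\[ g:=\frac{Q^{2^{m+n}}}{(x_{m+n}-x_m)^{d}}\in\cG_0,\qquad\nu_g=2^{m+n}\cdot\one_W-d\cdot\one_{Z(B)}. \]
For each residue class modulo $B$, choose a representative $A$ as in Lemma \ref{lem:rep}, and let $l$ exceed the degrees of all these representatives. By Theorem \ref{thm:product}, there is a product $T$ of powers of the $T_{i,j}$ with $g/T\equiv1\pmod{\pi^{2^l}}$. By \eqref{eq:divT}, $\nu_T$ is a finite sum $\sum_D\kappa_D\one_{Z(D)}$ over binomials $D$, with $\kappa_D\in\ZZ$. Let
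\[ \nu':=\sum_{D\mid B}\kappa_D\one_{Z(D)}. \]
For each chosen representative $A$, we get
\[ \widehat{\nu_g}(A)\equiv\widehat{\nu_T}(A)=\widehat{\nu'}(A)\pmod p. \]
The congruence is Lemma \ref{lem:fourier}. The equality holds by \eqref{eq:orth}, because every binomial dividing $A$ divides $B$.

Both $\nu_g$ and $\nu'$ are supported on the finite group $Z(B)$, and the $\chi_A$ run through all its characters. As the order $2^{m+n}$ of this group is prime to $p$, Fourier inversion gives $\nu_g\equiv\nu'\pmod p$.

Let $a\in J$ have portrait $(m,n)$. If $a\in Z(X^i+X^j)$, then $i\geq m$ and $n\mid j-i$. For a binomial of degree at most $m+n$, this forces $X^i+X^j=B$. Hence $\nu'(a)=\kappa_B$, and
\[ 2^{m+n}\cdot\one_W(a)\equiv\kappa_B+d\pmod p. \]
The right hand side does not depend on $a$. Since $W$ is not empty, it contains all points of portrait $(m,n)$, and so $Q=\Phi_{m,n}$.
\end{proof}

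\begin{rem}
As $\Phi_{m,n}$ is monic in $x$, a factorization over $\overline{\mathbb{Q}}$ would reduce to a factorization over $\overline{\FF}_{11}$. The case $p=11$ thus gives an algebraic proof of the irreducibility in characteristic zero.
\end{rem}

\section{Gonality and the exceptional primes}\label{sec:final}

Once the curves are known to be irreducible, Ogg's method of counting points \cite{Ogg} determines their gonality over a fixed finite field up to a constant factor. This application of irreducibility is described in \cite[\S 4]{DKOPRW}, and the same count is used for the components in \cite[\S 4]{DP}.

\begin{cor}
Let $q$ be a power of an odd prime which is not exceptional, and let $\delta=\deg_x\Phi_{m,n}$. Then the gonality $\gamma$ over $\Fq$ of the curve $\Phi_{m,n}=0$ satisfies
\[ \frac{\delta}{2(q+1)}\leq\gamma\leq\frac{\delta}{2}. \]
\end{cor}

\begin{proof}
By Theorem \ref{thm:irreducible}, the curve is geometrically irreducible. Each root $a/\pi$ of $\Phi_{m,n}$ has valuation $-1$ in $\Fq\ls{\pi}$, so it generates this ramified quadratic extension of $\Fq\ls{1/c}$. Hence the smooth projective model has $\delta/2$ points above $c=\infty$, all rational over $\Fq$. They are simple poles of $x$, and $x$ has no other poles. This gives the upper bound. A curve with a map of degree $\gamma$ to $\mathbb{P}^1$ over $\Fq$ has at most $\gamma(q+1)$ rational points, which gives the lower bound.
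\end{proof}

\begin{rem}\label{rem:exceptional}
Proposition \ref{prop:leading} is false for every exceptional prime. Indeed, such a prime satisfies $2^j-1=p\,(2^i-1)=:M$ for some $j>i\geq1$. By Lemma \ref{lem:ET}(3),
\[ \rho_M\bigl(T_{0,j}/T_{0,i}^{\,p}\bigr)=2z\,t^{-2^{j-1}}-2z^p\,t^{-p2^{i-1}}=2^{j}z^{-M-2}+\ldots, \]
so $(M,M+2)$ is a leading exponent, and it is not basic. This function is itself a product of powers of the $T_{i,j}$, so it contradicts neither the conclusion of Theorem A nor that of Theorem B. However, the additional exponent stops the induction of Section \ref{sec:leading}. Extending Theorem A to these primes by our method would require control over more than the first term of the expansion.
\end{rem}

\end{document}
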